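\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\cF{{\mathcal F}}
\def\cU{{\mathcal U}}
\def\TT{{\mathbb T}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\EE{{\mathbb E}}
\def\vep{\varepsilon}
\def\loc{{\rm loc}}

\title[Robust mixing of conservative diffeomorphisms]{Robust mixing of conservative partially hyperbolic diffeomorphisms: zero center exponent and DA diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $C^2$ volume preserving, accessible, partially hyperbolic diffeomorphism with one-dimensional center. We prove that $f$ is $C^1$ robustly topologically mixing, among all diffeomorphisms, unless the center derivatives of its iterates are uniformly bounded. Nothing is assumed about the center Lyapunov exponent, the manifold, or the integrability of the center bundle. The main step shows that, outside the bounded case, a vanishing center exponent forces the SH property of Pujals and Sambarino for both $f$ and $f^{-1}$.

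We deduce that every volume preserving $C^2$ DA diffeomorphism of $\TT^3$ is robustly mixing. If it is not Anosov, both strong foliations are minimal for every $C^2$ diffeomorphism in a $C^1$ neighborhood of it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the following question: when does the transitivity of a conservative diffeomorphism survive perturbations that do not preserve volume? A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{topologically mixing} if, for any non-empty open sets $U,V$, the set $f^n(U)$ meets $V$ for all large $n$. This implies transitivity. We say that a property of $f$ is \emph{robust} if it is shared by all diffeomorphisms in a $C^1$ neighborhood of $f$, conservative or not.

The classical non-hyperbolic examples of robust transitivity, due to Shub \cite{Sh}, Ma\~n\'e \cite{Ma}, and Bonatti and D\'iaz \cite{BD}, are \emph{partially hyperbolic}. This means that there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-trivial, and a Riemannian metric for which
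$$|Tf\,v^s|<\min\{1,|Tf\,v^c|\}\le \max\{1,|Tf\,v^c|\}<|Tf\,v^u|$$
whenever $v^\sigma\in E^\sigma(x)$ are unit vectors. We always assume $\dim E^c=1$. The bundles $E^s$ and $E^u$ are tangent to the \emph{strong foliations} $\cF^s$ and $\cF^u$. A foliation is \emph{minimal} if all its leaves are dense. The diffeomorphism is \emph{accessible} if any two points are joined by a finite chain of arcs in strong leaves.

Suppose that $f$ is $C^2$, is accessible, and preserves a smooth volume $m$, normalized to have mass one. Then $f$ is transitive \cite{Br}, and $m$ is ergodic and even mixing \cite{BW,HHU}. Accessibility is $C^1$ open \cite{Di}, so these conclusions persist under conservative $C^2$ perturbations. They need not persist under dissipative ones. Shi \cite{Shi} approximated partially hyperbolic automorphisms of Heisenberg nilmanifolds by diffeomorphisms with a proper attractor. In these automorphisms the action on $E^c$ is isometric.

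The known positive results in the $C^1$ topology start from some hyperbolicity of the center bundle. Following Pujals and Sambarino \cite{PS}, we say that $f$ has the \emph{SH property} if there are $b>0$ and $\lambda>1$ such that every unstable disk of radius one contains a point $z$ with
\begin{equation}\label{e.SH}
\|Tf^n|_{E^c(f^\ell z)}\|\ge b\lambda^n\quad\text{for all } n,\ell\ge0 .
\end{equation}
They proved that SH makes the minimality of $\cF^s$ robust. Herrera Torres and Oliveira \cite{HO} studied robust transitivity of accessible conservative systems with SH as a hypothesis. Yang \cite{Ya} proved that an accessible conservative $C^2$ diffeomorphism is robustly transitive if its center exponent
$$\lambda^c(m)=\int\log\|Tf|_{E^c}\|\,dm$$
is not zero. In view of Shi's examples, he asked whether a vanishing exponent always prevents robust transitivity. More recently, Crovisier and Potrie \cite{CP} obtained robust mixing on a $C^1$ open and dense set of conservative systems. Their proof is perturbative and does not decide whether a given system belongs to that set. For one explicit family on $\TT^3$, robust transitivity has been established with computer assistance \cite{CHT}.

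\subsection{Statement of the main results}
We say that the center of $f$ is \emph{neutral} if
$$\sup\{\|Tf^n|_{E^c(x)}\|:x\in M,\ n\in\ZZ\}<\infty .$$
In our setting this is equivalent to $Tf$ preserving a continuous norm on $E^c$, by the Liv\v{s}ic theorem of Wilkinson \cite{Wi}. We show that this is the only possible obstruction.

\begin{main}\label{m.mixing}
Let $f$ be a $C^2$ volume preserving, accessible, partially hyperbolic diffeomorphism with one-dimensional center. If the center is not neutral, then $f$ is robustly topologically mixing.
\end{main}

For instance, a single hyperbolic periodic point implies robust mixing. Ponce and Tahzibi \cite{PT} constructed conservative diffeomorphisms homotopic to Anosov with $\lambda^c(m)=0$. The theorem applies to them (see Theorem~\ref{m.DA}), so Yang's question has a negative answer. In fact, a zero exponent produces hyperbolicity in both time directions.

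\begin{main}\label{m.SH}
Let $f$ be as in Theorem~\ref{m.mixing}, with non-neutral center. If $\lambda^c(m)\ge0$, then $f$ has the SH property. In particular, if $\lambda^c(m)=0$, then both $f$ and $f^{-1}$ have it.
\end{main}

\begin{remark}
Shi's examples show that the neutral case must be excluded. We do not claim that every neutral system fails to be robustly transitive. For perturbations of time-one maps in finer topologies, see Tsujii and Zhang \cite{TZ}.
\end{remark}

\begin{remark}
On a $3$-manifold whose fundamental group is not virtually solvable, conservative partially hyperbolic $C^2$ diffeomorphisms are accessible \cite{FP1,FP2}. Transitive systems with neutral center in dimension three are classified in \cite{BZ}. Hence, on such a manifold, every conservative partially hyperbolic $C^2$ diffeomorphism is robustly mixing unless, up to finite lifts and iterates, it is topologically conjugate to the time-one map of a topological Anosov flow.
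\end{remark}

\subsection{Structure of the proof of Theorems \ref{m.mixing} and \ref{m.SH}}
If SH fails, there is an unstable disk $D$ on which all forward center derivatives are bounded from above. The usual approach is to study the Gibbs $u$-states generated by $D$. When $\lambda^c(m)=0$ this gives no contradiction, since the only such state may be $m$ itself. We build a different measure, which gives weight mainly to the rare times at which the center derivative is not too small. The proof has three steps.
\begin{enumerate}
\item[(a)] We iterate the volume on a thin tube around $D$, weighted by a power of the center derivative, as in Patterson's construction of conformal measures \cite{Pa}. If the total weight diverges, we obtain a conformal measure $\nu$. Its conditional measures on unstable leaves are comparable to leaf volume.
\item[(b)] The same holds on \emph{stable} leaves. This is the central point. To accumulate a weight $L$ it is enough to use a tube whose volume is a power of $1/L$. Since $f$ preserves volume, a convexity argument then bounds the total entropy produced along stable leaves by $C\log L$, which is negligible compared to $L$.
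\item[(c)] By accessibility, a conformal measure with these two properties is comparable to $m$. This forces the center to be neutral. The argument is a version, for measures, of the julienne method of Pugh and Shub \cite{PSh} and Burns and Wilkinson \cite{BW}.
\end{enumerate}
Robust mixing is then obtained by intersecting center-unstable disks of uniform size with almost dense families of stable disks, as in \cite{PS,Ya}.

\subsection{DA diffeomorphisms}
A \emph{DA diffeomorphism} is a partially hyperbolic diffeomorphism of $\TT^3$ homotopic to a linear Anosov map whose eigenvalues have three distinct moduli. The study of robustly minimal strong foliations goes back to Bonatti, D\'iaz and Ures \cite{BDU}. For DA diffeomorphisms, Rodriguez Hertz, Ures and Yang \cite{HUY} proved that $\cF^s$ is robustly minimal under a lower bound on the center-unstable Jacobian. This bound makes the center exponent of every Gibbs $u$-state positive. They also built examples, in particular homotopy classes, in which both foliations are robustly minimal. Avila, Crovisier and Wilkinson \cite{ACW} gave a criterion for the minimality of $\cF^u$ which assumes SH and a transversality condition. They also announced, with Eskin, Potrie and Zhang, the minimality of $\cF^u$ for $C^{1+}$ Anosov diffeomorphisms of $\TT^3$ with expanding center. Combining their criterion with our results gives the following.

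\begin{main}\label{m.DA}
Every volume preserving $C^2$ DA diffeomorphism $f$ is robustly topologically mixing. If $f$ is accessible, which is always the case when $f$ is not Anosov, it has a $C^1$ neighborhood $\cU$ such that:
\begin{enumerate}
\item both strong foliations of every $C^2$ diffeomorphism $g\in\cU$ are minimal;
\item for every $g\in\cU$, the foliation $\cF^s_g$ is minimal if $\lambda^c(m)\ge 0$, and $\cF^u_g$ is minimal if $\lambda^c(m)\le0$.
\end{enumerate}
\end{main}

\subsection{Structure of the paper}
Section~\ref{s.prelim} collects background. Step (c) is carried out in Section~\ref{s.rigid}, and steps (a) and (b) in Section~\ref{s.tame}. Theorems~\ref{m.mixing} and~\ref{m.SH} are proved in Section~\ref{s.mixing}, and Theorem~\ref{m.DA} in Section~\ref{s.DA}.

\section{Preliminaries}\label{s.prelim}

In Sections~\ref{s.prelim}--\ref{s.mixing}, $f$ is a $C^2$ accessible partially hyperbolic diffeomorphism with $\dim E^c=1$ which preserves $m$. The letter $C$ denotes constants that may change from line to line, and $a\asymp b$ means $C^{-1}\le a/b\le C$.

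\subsection{Distortion}
Put $d=\dim M$ and $d_\sigma=\dim E^\sigma$, and write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Let $\cF^\sigma_r(x)$ be the open $r$-ball around $x$ in its leaf, and let $\cF^\sigma_\loc(x)=\cF^\sigma_{r_0}(x)$ for a fixed small $r_0$. For $n\in\ZZ$ and $\sigma=s,u$ set
$$c_n(x)=\|Tf^n|_{E^c(x)}\|,\qquad \varphi=\log c_1,\qquad J^\sigma_n(x)=|\det Tf^n|_{E^\sigma(x)}|.$$
Fix $\theta\in(0,1)$ such that
$$\|Tf|_{E^s}\|\le\theta\min\{1,c_1\},\qquad \|Tf^{-1}|_{E^u}\|\le\theta\min\{1,c_{-1}\}.$$
Since $f$ preserves $m$ and the angles between the bundles are bounded below,
\begin{equation}\label{e.vol}
J^s_n\,c_n\,J^u_n\asymp1 .
\end{equation}
The bundles are H\"older continuous. Fix $\alpha\in(0,1)$ such that $\varphi$, $\log J^s_1$ and $\log J^u_1$ are $\alpha$-H\"older. For $\xi_n\in\{c_n,J^s_n,J^u_n\}$ and $n\ge0$ we then have
\begin{equation}\label{e.dist}
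\Big|\log\frac{\xi_n(x)}{\xi_n(y)}\Big|\le C\sum_{j=0}^{n-1}d(f^jx,f^jy)^\alpha .
\end{equation}

\subsection{Plaque families}
We do not assume dynamical coherence. By \cite[Theorem 5.5]{HPS}, there is a continuous family of $C^1$ disks $W^{cs}(x)$, with $W^{cs}(x)$ tangent to $E^{cs}(x)$ at $x$, which is locally invariant: $f$ maps a neighborhood of uniform size of $x$ in $W^{cs}(x)$ into $W^{cs}(fx)$. Let $W^{cu}(x)$ be the analogous family for $f^{-1}$. By transversality, if $y$ is close to $x$, then $\cF^u_\loc(y)$ meets $W^{cs}(x)$, and $\cF^s_\loc(y)$ meets $W^{cu}(x)$, within distance $Cd(x,y)$ of $x$.

\begin{lemma}\label{l.plaque}
There is $\vep_0>0$ with the following property. Suppose that $\sum_{j=0}^n(rc_j(x))^\alpha\le\vep_0$, that $y\in W^{cs}(x)\cup\cF^s_\loc(x)$, and that $d(x,y)\le r$. Then
$$d(f^jx,f^jy)\le Crc_j(x)\quad\text{and}\quad c_j(y)\asymp c_j(x)\qquad\text{for }0\le j\le n.$$
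The same holds for $f^{-1}$, with $W^{cu}$ and $\cF^u_\loc$.
\end{lemma}

\begin{proof}
Use the norm $|w|'=\max\{|w^s|,|w^c|,|w^u|\}$ on $TM$, and write $f^jy=\exp_{f^jx}(w_j)$. As long as $w_0,\dots,w_j$ are small, $f^{j+1}y$ lies in the plaque or in the local stable leaf of $f^{j+1}x$. So the unstable component of $w_{j+1}$ is not the largest one. Since $w_{j+1}=Tf\,w_j+O(|w_j|^2)$, we get
$$|w_{j+1}|'\le c_1(f^jx)\,|w_j|'\,(1+C|w_j|').$$
We have $\sum_j rc_j(x)\le\vep_0$. For $\vep_0$ small, induction therefore gives $|w_j|'\le2|w_0|'c_j(x)$ for all $j\le n$. The second assertion follows from \eqref{e.dist}.
\end{proof}

\subsection{Regular measures}
For $\sigma=s,u$, a \emph{$\sigma$-box} is a small open set $Q=\Psi(\DD\times T)$ of the following kind. The sets $\DD\subset\RR^{d_\sigma}$ and $T\subset\RR^{d-d_\sigma}$ are open balls. In a smooth chart, $\Psi(w,t)=(w,\gamma_t(w))$, where $\gamma_t(0)=t$ and the graph of each $\gamma_t$ lies in a leaf of $\cF^\sigma$. These graphs are the \emph{plaques} of $Q$. The maps $\gamma_t$ are uniformly $C^1$, and $\Psi$ is H\"older continuous \cite{PSW}.

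\begin{definition}
A finite measure $\nu$ is \emph{$K$-regular on $Q$} if its conditional measures on the plaques have densities, with respect to Lebesgue measure on $\DD$, whose supremum is at most $K$ times their infimum. It is \emph{$\sigma$-regular} if for every $\sigma$-box $Q$ it is $K$-regular on $Q$ for some $K$.
\end{definition}

In the coordinates $\Psi$, being $K$-regular is equivalent to
\begin{equation}\label{e.reg}
\int a(w)\chi(t)\,d\nu\le K\int a'(w)\chi(t)\,d\nu
\end{equation}
for all continuous, compactly supported $a,a',\chi\ge0$ with $\int a=\int a'$. So $K$-regularity passes to mixtures and to weak$^*$ limits. The absolute continuity of the strong foliations \cite{BP} says that $m$ is $s$-regular and $u$-regular.

We will use regularity as follows. Let $\nu$ be $\sigma$-regular, and fix a finite cover of $M$ by $\sigma$-boxes. Let $X,Y$ be Borel sets in one of these boxes. Suppose that every plaque which meets $X$ intersects $X$ in leaf volume at most $v_X$, and intersects $Y$ in leaf volume at least $v_Y$. Then
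\begin{equation}\label{e.compare}
\nu(X)\le C\,\frac{v_X}{v_Y}\,\nu(Y).
\end{equation}

\subsection{Consequences of accessibility}
By \cite[Corollary 0.2]{BW}, the system $(f,m)$ has the Kolmogorov property. In particular it is mixing.

We also need the standard fact that accessibility is uniform (see \cite{Wi}): \emph{there is $k$ such that any two points are joined by a chain of at most $k$ arcs in local strong leaves.} Indeed, the points reached from a given point with at most $j$ arcs of length at most $r_0/2$ form a compact set. By Baire's theorem, one of these sets has non-empty interior $O$. Every point is joined to $O$ by a chain. By continuity of the foliations, nearby points are joined to $O$ by chains with the same number of arcs. Compactness of $M$ gives the claim.

\section{Conformal measures that are regular along both foliations}\label{s.rigid}

Let $t\in\RR$. A probability measure $\nu$ is \emph{$t$-conformal} if $\nu(f(X))=\int_Xc_1^t\,d\nu$ for every Borel set $X$. Then $\nu(f^n(X))=\int_Xc_n^t\,d\nu$ for all $n\in\ZZ$, so $\nu$ is also $t$-conformal for $f^{-1}$. The main result of this section is the following.

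\begin{proposition}\label{p.rigid}
Let $\nu$ be $t$-conformal, $s$-regular and $u$-regular. Then $\nu=\rho\, m$ with $\rho\asymp1$. If $t\neq0$, the center is neutral.
\end{proposition}

Fix such a measure $\nu$; constants in this section may depend on it. Put
$$\Theta(x,r)=\frac{\nu(B(x,r))}{r^{d+t}} .$$
We first show that $\Theta$ is almost invariant when the radius evolves according to the center derivative.

\begin{lemma}\label{l.orbit}
There is $\vep_1>0$ such that, if $\sum_{j=0}^n(rc_j(p))^\alpha\le\vep_1$, then
$$\Theta(f^np,\,rc_n(p))\le C\,\Theta(p,Cr)\quad\text{and}\quad \Theta(p,r)\le C\,\Theta(f^np,\,Crc_n(p)).$$
\end{lemma}

\begin{proof}
The second inequality is the first one for $f^{-1}$, so we prove only the first. Put $R_j=rc_j(p)$ and $q=f^np$. For a large constant $C_1$ let
$$Z=\{w:\ d(f^jw,f^jp)\le C_1R_j\ \text{ for }0\le j\le n\}.$$
We take $\vep_1$ small after choosing $C_1$. Then each pair of sets compared below lies in a single box. By \eqref{e.dist}, the functions $c_n,J^s_n,J^u_n$ are comparable on $Z$ to their values at $p$.

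Let $y\in B(q,R_n)$. The leaf $\cF^s_\loc(y)$ meets $W^{cu}(q)$ at a point $f^nz$ with $d(f^nz,q)\le CR_n$. Lemma~\ref{l.plaque} for $f^{-1}$ gives $d(f^jz,f^jp)\le CR_j$ for $0\le j\le n$, and hence $c_j(z)\asymp c_j(p)$. Applying Lemma~\ref{l.plaque} at $z$, we see that $\cF^s_r(z)\subset Z$ if $C_1$ is large enough. The disk $f^n(\cF^s_r(z))$ lies in the stable plaque of $y$, and its leaf volume is at least $C^{-1}r^{d_s}J^s_n(p)$. So \eqref{e.compare} gives
\begin{equation}\label{e.one}
\nu(B(q,R_n))\le C\,\frac{R_n^{d_s}}{r^{d_s}J^s_n(p)}\,\nu(f^nZ).
\end{equation}

Now let $w,w'\in Z$ lie in the same unstable plaque. By induction on $j\le n$, the points $f^jw$ and $f^jw'$ lie in the same local unstable leaf, at distance at most $CR_j$. Hence $Z$ meets the plaque of $w$ in leaf volume at most $CR_n^{d_u}/J^u_n(p)$. The ball $B(p,2C_1r)$ meets this plaque in leaf volume at least $C^{-1}r^{d_u}$. Therefore
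\begin{equation}\label{e.two}
\nu(Z)\le C\,\frac{R_n^{d_u}}{r^{d_u}J^u_n(p)}\,\nu(B(p,2C_1r)).
\end{equation}

Conformality gives $\nu(f^nZ)\le Cc_n(p)^t\nu(Z)$. Combining this with \eqref{e.one}, \eqref{e.two} and \eqref{e.vol}, and using $d=d_s+d_u+1$, we obtain
$$\nu(B(q,R_n))\le C\,c_n(p)^{d+t}\,\nu(B(p,2C_1r)).$$
This is the first inequality.
\end{proof}

\begin{lemma}\label{l.leaf}
If $x'\in\cF^s_\loc(x)\cup\cF^u_\loc(x)$, then $\nu(B(x,r))\le C\nu(B(x',Cr))$ for all $r$ smaller than a uniform constant.
\end{lemma}

\begin{proof}
By symmetry, assume that $x'\in\cF^s_\loc(x)$. We may also assume that $d(x,x')>r$. By \eqref{e.dist}, for $j\ge0$ the function $c_j$ is comparable to $c_j(x)$ on $\cF^s_\loc(x)$. Hence
$$d(f^jx,f^jx')\le C\theta^j\min\{1,c_j(x)\}.$$
So there is a first $n\geq1$ with $d(f^nx,f^nx')\le rc_n(x)$. By the minimality of $n$,
$$rc_j(x)\le\min\{re^{j\|\varphi\|_\infty},\,C\theta^j\}\qquad\text{for }0\le j\le n.$$
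It follows that $\sum_{j\le n}(rc_j(x))^\alpha$ tends to zero with $r$, uniformly in $x$ and $x'$. The same is true of the corresponding sum at $x'$. We can thus apply Lemma~\ref{l.orbit} along both orbits:
$$\Theta(x,r)\le C\,\Theta(f^nx,Crc_n(x))\le C\,\Theta(f^nx',Crc_n(x'))\le C\,\Theta(x',Cr).$$
The middle inequality comes from an inclusion between balls of comparable radii, which holds by the choice of $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rigid}]
By Lemma~\ref{l.leaf} and uniform accessibility,
$$\nu(B(x,r))\le C\,\nu(B(x',Cr))$$
for \emph{all} $x,x'\in M$ and all small $r$. By Fubini's theorem, $\int\nu(B(x,r))\,dm(x)\asymp r^d$. Integrating the inequality in $x'$, and separately in $x$, we find that $\nu(B(x,r))\asymp r^d$ for every $x$ and all small $r$. Hence $\nu=\rho\,m$ with $\rho\asymp1$.

Since $m$ is invariant, conformality reads $\rho\circ f^n=c_n^t\,\rho$ almost everywhere. If $t\ne0$, then $c_n\asymp1$ almost everywhere, uniformly in $n\in\ZZ$. By continuity this holds everywhere.
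\end{proof}

\section{Unstable disks without center expansion}\label{s.tame}

We call an unstable disk $D=\cF^u_r(p)$ \emph{tame} if $\sup\{c_n(y):y\in D,\ n\ge0\}<\infty$.

\begin{proposition}\label{p.tame}
Suppose that the center is not neutral and that $D$ is tame. For every $\vep>0$, the set
$$X_\vep=\Big\{x:\ \sum_{n\ge0}c_n(x)^\alpha<\infty\ \text{ and }\ d(f^nx,f^nD)<\vep\ \text{ for all }n\ge0\Big\}$$
has positive volume.
\end{proposition}

We will use it through the following consequence.

\begin{corollary}\label{c.tame}
Suppose that the center is not neutral and that $D$ is tame. Then $\lambda^c(m)<0$. Moreover, for every $\vep>0$, the disk $f^n(D)$ is $\vep$-dense in $M$ for all large $n$.
\end{corollary}

\begin{proof}
On $X_\vep$ the Birkhoff sums $\log c_n$ of $\varphi$ tend to $-\infty$. As $m$ is ergodic, this excludes $\int\varphi\,dm>0$. It also excludes $\int\varphi\,dm=0$, because in that case $\liminf|\log c_n|=0$ almost everywhere, by Atkinson's theorem \cite{At}. Since $m$ is mixing, $f^n(X_\vep)$ is $\vep$-dense for large $n$. Then $f^n(D)$ is $2\vep$-dense.
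\end{proof}

The rest of the section proves Proposition~\ref{p.tame}. We assume that $D$ is tame and that $m(X_\vep)=0$ for some $\vep>0$. We will construct an $\alpha$-conformal measure which is $s$-regular and $u$-regular. By Proposition~\ref{p.rigid}, the center is then neutral.

The construction depends on a large parameter $L$. Constants may depend on $D$ but not on $L$.

\subsection{Construction of the measure}
Put $\delta=L^{-2/\alpha}$. Fix a $u$-box centered at $p$ whose central plaque has its closure inside $D$. Since $\Psi$ is H\"older, there is an open union $\Omega_L$ of plaques of this box which lies within distance $\delta$ of the central plaque and satisfies
\begin{equation}\label{e.tube}
m(\Omega_L)\ge L^{-C}.
\end{equation}
Let $\mu_L$ be the normalized restriction of $m$ to $\Omega_L$, and put
$$S_n(x)=\sum_{j=0}^nc_j(x)^\alpha,\qquad \tau(x)=\min\{n:S_n(x)>L\}.$$

For $x\in\Omega_L$, the plaque $W^{cs}(x)$ meets $D$ at a point $y$ with $d(x,y)\le C\delta$. If $n<\tau(x)$, then $\sum_{j\le n}(C\delta c_j(x))^\alpha\le C/L$. For $L$ large, Lemma~\ref{l.plaque} gives
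$$d(f^nx,f^ny)\le CL^{-1/\alpha}<\vep\qquad\text{and}\qquad c_n(x)\le Cc_n(y).$$
In particular, the points of $\Omega_L$ with $\tau=\infty$ belong to $X_\vep$. So $\tau$ is finite $\mu_L$-almost everywhere. Since $D$ is tame and $\varphi$ is bounded, we also get
\begin{equation}\label{e.top}
c_n(x)\le C\qquad\text{for }x\in\Omega_L\text{ and }0\le n\le\tau(x).
\end{equation}

Define a measure $\nu_L$ on $M$ by
$$\int\psi\,d\nu_L=\frac1L\int\sum_{n<\tau(x)}c_n(x)^\alpha\,\psi(f^nx)\,d\mu_L(x).$$
By \eqref{e.top}, its mass lies between $1-C/L$ and $1$. From now on $L\to\infty$ along a sequence for which $\nu_L$ converges to a probability measure $\nu$.

\begin{lemma}
The measure $\nu$ is $\alpha$-conformal.
\end{lemma}

\begin{proof}
For continuous $\psi$, the sum telescopes:
$$\int\big(\psi-c_1^\alpha\,\psi\circ f\big)\,d\nu_L=\frac1L\int\big(\psi(x)-c_{\tau(x)}(x)^\alpha\,\psi(f^{\tau(x)}x)\big)\,d\mu_L(x).$$
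The right side is $O(1/L)$ by \eqref{e.top}.
\end{proof}

\subsection{Regularity along unstable leaves}

\begin{lemma}
The measure $\nu$ is $u$-regular.
\end{lemma}

\begin{proof}
Fix a $u$-box $Q$. The measure $\mu_L$ is a mixture of measures on the plaques $\Delta$ of $\Omega_L$, with densities comparable to one. Call a plaque $\Gamma$ of $Q$ \emph{complete} for $(\Delta,n)$ if $f^{-n}(\Gamma)\subset\Delta$ and $S_n\le L$ on $f^{-n}(\Gamma)$. On a complete plaque, the contribution of $(\Delta,n)$ to $\nu_L$ has a density comparable to a multiple of $(c_n^\alpha/J^u_n)\circ f^{-n}$. By \eqref{e.dist}, the complete plaques together contribute a measure which is $K$-regular on $Q$, with $K$ independent of $L$. It remains to show that the rest of $\nu_L|_Q$ has mass $O(1/L)$.

Let $x\in\Delta$ and $n<\tau(x)$, and suppose that $f^nx$ lies in a plaque $\Gamma$ which is not complete. There are two possibilities.

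The first is that $f^{-n}(\Gamma)\not\subset\Delta$. Then $x$ is within $C\theta^n$ of $\partial\Delta$. By \eqref{e.top}, such pairs $(x,n)$ contribute at most $L^{-1}\sum_nC\theta^n$.

The second is that $S_n(x')>L$ for some $x'\in f^{-n}(\Gamma)$. For $j\le n$, \eqref{e.dist} and \eqref{e.top} give
$$|c_j(x')^\alpha-c_j(x)^\alpha|\le C\theta^{\alpha(n-j)}.$$
Hence $L-C<S_n(x)\le L$. For each $x$, the sum of $c_n(x)^\alpha$ over the times $n$ with this property is bounded, again by \eqref{e.top}. So these pairs also contribute $O(1/L)$.
\end{proof}

\subsection{Regularity along stable leaves}

\begin{lemma}\label{l.sreg}
The measure $\nu$ is $s$-regular.
\end{lemma}

\begin{proof}
Fix an $s$-box $Q$. We add a small noise along stable leaves to the orbits defining $\nu_L$. We then show that one more application of the noise hardly changes their total distribution.

\smallskip
\emph{Step 1: an extension of $f$.} On $\hat M=M\times\RR$ consider
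$$\hat f(x,v)=(fx,\,v+\varphi(x)).$$
This map preserves the infinite measure $\hat m=m\times dv$. For $x'\in\cF^s(x)$ put
$$\beta(x,x')=\sum_{j\ge0}\big(\varphi(f^jx)-\varphi(f^jx')\big).$$
The sets $\{(x',v+\beta(x,x')):x'\in\cF^s(x)\}$ form an $\hat f$-invariant partition of $\hat M$ into \emph{lifted stable leaves}. If $x$ and $x'$ are at distance $r$ in their leaf, then $|\beta(x,x')|\le Cr^\alpha$.

For $x\in Q$, let $\pi(x)$ be the center of its plaque. The lifted plaques in $Q\times\RR$ are the level sets of
$$(x,v)\mapsto\big(\pi(x),\,v-\beta(\pi(x),x)\big).$$
Let $P$ be the operator which acts on $Q\times\RR$ as the conditional expectation with respect to $\hat m$ and this partition, and which acts as the identity elsewhere. It describes the action on densities of the following random move. A point $(x,v)$ with $x\in Q$ jumps to $(x',v+\beta(x,x'))$, where $x'$ is drawn from the conditional measure of $m$ on the plaque of $x$. Other points do not move.

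Put $UG=G\circ\hat f^{-1}$, fix $k\ge1$, and let $P_k=U^kPU^{-k}$. This is the same kind of operator, for the images of the lifted plaques under $\hat f^k$. Its moves stay in lifted stable leaves, and their projections to $M$ have length at most $C\theta^k$. The operators $U^{\pm1}$, $P$ and $P_k$ are bounded for the norm
$$\|G\|=\int e^{\alpha v}\,|G|\,d\hat m,$$
because they come from moves that preserve $\hat m$ and change $v$ by a bounded amount.

\smallskip
\emph{Step 2: noisy orbits.} Let $(x_0,v_0)$ have law $\mu_L\times dv|_{[0,1]}$. Obtain $(x_{n+1},v_{n+1})$ from $(x_n,v_n)$ by making an independent $P_k$-move and then applying $\hat f$. The point $(x_n,v_n)$ stays on the lifted stable leaf of $\hat f^n(x_0,v_0)$. Since $f$ contracts stable leaves, for all $n$ we have
\begin{equation}\label{e.shadow}
d(x_n,f^nx_0)\le C\theta^k,\qquad |v_n-v_0-\log c_n(x_0)|\le C\theta^{\alpha k}.
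\end{equation}

Choose $N=N(L)\geq 1$ so large that replacing $\tau$ by $\tau'=\min\{\tau,N\}$ changes $\nu_L$ by a measure of mass at most $1/L$. We regard $\tau'=\tau'(x_0)$ as a random variable. Let $G$ be the density, with respect to $\hat m$, of the measure
$$Y\mapsto\EE\sum_{n<\tau'}1_Y(x_n,v_n).$$
Let $G_{\rm in}$ and $G_{\rm out}$ be the densities of $(x_0,v_0)$ and of $(x_{\tau'},v_{\tau'})$. These three functions are bounded and compactly supported. The event $\{n<\tau'\}$ depends only on $x_0$, so
\begin{equation}\label{e.green}
G+G_{\rm out}=G_{\rm in}+UP_kG .
\end{equation}
By \eqref{e.top} and \eqref{e.shadow}, there is $v_*$, independent of $L$, such that $G$, $P_kG$, $G_{\rm in}$ and $G_{\rm out}$ vanish on $\{v>v_*\}$. Moreover,
\begin{equation}\label{e.mass}
\|G\|+\|P_kG\|\le CL,\qquad \|G_{\rm in}\|+\|G_{\rm out}\|\le C .
\end{equation}

\smallskip
\emph{Step 3: the entropy estimate.} Let $\Phi(a)=(1+a)\log(1+a)-a$ for $a\ge0$. Then $\Phi'(a)=\log(1+a)\ge0$ and $\Phi''(a)=1/(1+a)$. By convexity and \eqref{e.green},
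$$\Phi(G)-\Phi(UP_kG)\le\Phi'(G)\,(G-UP_kG)\le G_{\rm in}\log(1+G).$$
We integrate, using the invariance of $\hat m$ and Jensen's inequality:
\begin{equation}\label{e.gap}
\int\big(\Phi(G)-\Phi(P_kG)\big)\,d\hat m\le\log\Big(1+\int G\,G_{\rm in}\,d\hat m\Big)\le C\log L .
\end{equation}
The last inequality holds because $\int G\,G_{\rm in}\,d\hat m\le\|G\|/m(\Omega_L)$, which is at most a power of $L$ by \eqref{e.tube} and \eqref{e.mass}.

Since $P_k$ is a conditional expectation, $\int\Phi'(P_kG)(G-P_kG)\,d\hat m=0$. So Taylor's formula and \eqref{e.gap} give
$$\int\frac{(G-P_kG)^2}{1+G+P_kG}\,d\hat m\le C\log L .$$
By the Cauchy--Schwarz inequality and \eqref{e.mass},
$$\|G-P_kG\|^2\le C\log L\int_{\{v\le v_*\}}e^{2\alpha v}(1+G+P_kG)\,d\hat m\le CL\log L .$$

Keep $k$ fixed and let $L\to\infty$. We have shown that $\|G-P_kG\|=o(L)$. By \eqref{e.green} and \eqref{e.mass}, it follows that $\|G-UG\|=o(L)$, and hence $\|G-U^kG\|=o(L)$. As $PG-G=U^{-k}(P_k-{\rm Id})U^kG$, we conclude that
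\begin{equation}\label{e.PG}
\|G-PG\|=o(L).
\end{equation}

\smallskip
\emph{Step 4: projection to $M$.} For a function $H\ge0$ on $\hat M$, let $[H]$ be the measure on $M$ with density $x\mapsto\int e^{\alpha v}H(x,v)\,dv$ with respect to $m$. On $Q\times\RR$, the function $PG$ depends only on $\pi(x)$ and $v-\beta(\pi(x),x)$. So on $Q$ the density of $[PG]$ is $e^{\alpha\beta(\pi(x),x)}$ times a function of $\pi(x)$. Since $m$ is $s$-regular, $[PG]$ is $K$-regular on $Q$, with $K$ independent of $L$ and $k$. By \eqref{e.PG}, the total variation of $L^{-1}([G]-[PG])$ tends to zero as $L\to\infty$.

Put $\kappa=\int_0^1e^{\alpha v}dv$. For a continuous function $\psi$ on $M$, \eqref{e.shadow} gives
$$\frac1L\int\psi\,d[G]=\frac1L\,\EE\sum_{n<\tau'}e^{\alpha v_n}\psi(x_n)=\kappa\int\psi\,d\nu_L+O(1/L)+\eta_{k,L},$$
where $\sup_L|\eta_{k,L}|\to0$ as $k\to\infty$. Write inequality \eqref{e.reg} for the measure $L^{-1}[PG]$. Letting $L\to\infty$ and then $k\to\infty$, we obtain \eqref{e.reg} for $\nu$.
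\end{proof}

Thus $\nu$ satisfies the hypotheses of Proposition~\ref{p.rigid} with $t=\alpha\neq0$, and the center is neutral. This proves Proposition~\ref{p.tame}.

\section{Robust mixing}\label{s.mixing}

In this section the center of $f$ is not neutral. The letter $g$ denotes a $C^1$ diffeomorphism close to $f$, not necessarily conservative, and we write $D_g(x)=\cF^u_{g,\loc}(x)$.

\subsection{The SH property}
An \emph{expanding step} of length $n\ge1$ from $x$ to $x'$, for $g$, is an inclusion
$$g^{-n}\big(\overline{D_g(x')}\big)\subset D_g(x)$$
such that $\|Tg^n|_{E^c_g}\|>2$ on the set on the left. Strong leaves and center bundles vary continuously with the point and the diffeomorphism. So the existence of an expanding step of length $n$ from $x$ is an open condition on $(x,g)$.

If $\cF^u_{r_0/2}(x)$ is not tame, then $f$ has an expanding step from $x$. Indeed, choose $y$ in this disk and $n\geq 0$ with $c_n(y)$ very large, so that $n$ is large as well. Then $x'=f^ny$ works, by \eqref{e.dist}.

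Suppose that there is an infinite sequence of consecutive expanding steps for $g$, starting at $x$, all of length at most $N$. The corresponding preimages of closed disks are nested. A point $z\in D_g(x)$ in their intersection satisfies \eqref{e.SH} for $g$, with $\lambda=2^{1/N}$ and with $b$ depending only on $N$. Together with compactness, these remarks prove the following.

\begin{lemma}\label{l.SH}
Let $\Lambda$ be a compact invariant set, saturated by unstable leaves, which contains no tame disk. Then there are $b>0$ and $\lambda>1$ such that, for every $x\in\Lambda$, the disk $D_f(x)$ contains a point satisfying \eqref{e.SH}. If $\Lambda=M$, the same holds, with the same constants, for every $g$ in a neighborhood of $f$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{m.SH}]
If $\lambda^c(m)\ge0$, there is no tame disk, by Corollary~\ref{c.tame}. Apply Lemma~\ref{l.SH} with $\Lambda=M$.
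\end{proof}

\subsection{Iterates of open sets}
Fix a narrow cone field around $E^{cu}$, forward invariant for all $g$ near $f$. A \emph{$cu$-disk of radius $r$} is a $C^1$ disk of dimension $d_u+1$, tangent to this cone field, which is an intrinsic ball of radius $r$ around its center. By transversality, for each small $r$ there is $\omega(r)>0$, uniform in $g$, with the following property: if $w$ is within $\omega(r)$ of the center of such a disk, then $\cF^s_{g,\loc}(w)$ meets the disk.

The next lemma is standard; compare \cite{ABV,PS}.

\begin{lemma}\label{l.disk}
Given $b>0$ and $\lambda>1$, there are $r>0$ and a neighborhood $\cU$ of $f$ with the following property. Let $g\in\cU$, and let $V$ be a neighborhood of a point $z$ which satisfies \eqref{e.SH} for $g$. Then $g^n(V)$ contains a $cu$-disk of radius $r$ for all large $n$.
\end{lemma}

\begin{proof}
By \eqref{e.SH} and domination, there is $N$, depending only on $b$ and $\lambda$, such that $Tg^N$ expands every vector of $E^{cu}_g(g^\ell z)$ by a factor of at least $4$, for all $\ell\ge0$. Choose a narrower invariant cone field, a radius $r'$, and a neighborhood $\cU$, so that $Tg^N$ expands vectors in these cones by a factor of at least $2$ on the balls $B(g^\ell z,r')$. Take a small disk in $V$ of dimension $d_u+1$, centered at $z$ and tangent to the narrower cones. Its inner radius around the orbit of $z$ doubles every $N$ iterates until it reaches $r'$, and then remains at least $r'$ at the multiples of $N$. At intermediate times it is smaller by at most a bounded factor.
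\end{proof}

The following lemma holds whatever the sign of $\lambda^c(m)$.

\begin{lemma}\label{l.dense}
For every $\vep>0$ there is a neighborhood $\cU$ of $f$ such that, for every $g\in\cU$ and every non-empty open set $V$, the set $g^n(V)$ is $\vep$-dense for infinitely many $n\ge0$.
\end{lemma}

\begin{proof}
Let $x\in M$. If $\cF^u_{r_0/2}(x)$ is not tame, there is an expanding step from $x$. If it is tame, one of its forward iterates is $\vep/2$-dense, by Corollary~\ref{c.tame}. By compactness there are $N$ and a neighborhood $\cU$ such that, for all $g\in\cU$ and $x\in M$, one of the following holds:
\begin{enumerate}
\item[(i)] there is an expanding step for $g$ from $x$, of length at most $N$;
\item[(ii)] $g^n(D_g(x))$ is $\vep$-dense for some $0\le n\le N$.
\end{enumerate}
Let $b,\lambda$ be the constants determined by $N$, and let $r$ be given by Lemma~\ref{l.disk}. Since $f$ is mixing, for every large $\ell$ the image under $f^\ell$ of every ball of radius $\omega(r)$ is $\vep/4$-dense. Fix such an $\ell$, large enough, and shrink $\cU$ so that Lemma~\ref{l.disk} applies and, for $g\in\cU$, these images under $g^\ell$ are $\vep/2$-dense and $g^\ell$ maps local stable leaves to sets of diameter less than $\vep/2$. Then $g^\ell$ maps every $cu$-disk of radius $r$ to an $\vep$-dense set.

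Given $V$ and $n_0$, choose $n\ge n_0$ such that $g^n(V)$ contains some disk $D_g(x)$. Starting from $x$, make expanding steps of length at most $N$ for as long as possible. If the process stops, then (ii) shows that a later iterate of $V$ is $\vep$-dense. If it does not stop, then $g^n(V)$ contains a point satisfying \eqref{e.SH}. A later iterate of $V$ then contains a $cu$-disk of radius $r$, and its image under $g^\ell$ is $\vep$-dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.mixing}]
Replacing $f$ by $f^{-1}$ if necessary, assume that $\lambda^c(m)\ge0$. By Corollary~\ref{c.tame} and Lemmas~\ref{l.SH} and~\ref{l.disk}, there are $r>0$ and a neighborhood $\cU$ of $f$ such that, for $g\in\cU$, all large forward iterates of any non-empty open set contain a $cu$-disk of radius $r$. Shrink $\cU$ according to Lemma~\ref{l.dense}, applied to $f^{-1}$ with $\vep=\omega(r)$.

Let $g\in\cU$, and let $V_1,V_2$ be non-empty open sets. Take a non-empty open set $V$ with $\overline V\subset V_2$. There are arbitrarily large $k$ for which $g^{-k}(V)$ is $\omega(r)$-dense. If $k$ is large enough, the local stable leaves of all points of $g^{-k}(V)$ lie in $g^{-k}(V_2)$. For such a $k$, the set $g^{-k}(V_2)$ meets every $cu$-disk of radius $r$. Hence $g^{n+k}(V_1)\cap V_2\ne\emptyset$ for all large $n$.
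\end{proof}

\section{Robustly minimal foliations for DA diffeomorphisms}\label{s.DA}

\subsection{The criterion of Avila, Crovisier and Wilkinson}
Let $g$ be partially hyperbolic and dynamically coherent, with oriented one-dimensional center foliation. In this setting, $\cF^u$ is \emph{$s$-transverse} in the sense of \cite[Section 1.3]{ACW} provided that, for every small $\eta>0$, every unstable leaf contains two paths $y,y':[0,1]\to M$ such that:
\begin{itemize}
\item $y(t)$ is joined to $y'(t)$ by a stable arc followed by a center arc, both of length less than $\eta$;
\item the center arcs at $t=0$ and $t=1$ are non-trivial and have opposite orientations.
\end{itemize}
The $u$-transversality of $\cF^s$ is defined symmetrically.

\begin{theorem}[{\cite[Theorem C and Proposition 1.5]{ACW}}]\label{t.ACW}
Suppose that $g$ is $C^2$ and that $\cF^u$ is $s$-transverse.
\begin{enumerate}
\item[(a)] Let $\Lambda$ be a non-empty compact invariant set, saturated by unstable leaves, on which the SH property holds. Then $\Lambda$ contains a disk tangent to $E^{cu}$.
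\item[(b)] If $M$ is the only non-empty compact invariant set saturated by unstable leaves, then $\cF^u$ is minimal.
\end{enumerate}
\end{theorem}

In (a), the stable leaves through the disk fill an open set of points whose orbits converge to $\Lambda$. So $\Lambda=M$ if $g$ is transitive.

\subsection{Transversality of the strong foliations}
Let $g$ be a $C^1$ DA diffeomorphism with linear part $A$. Replacing $g$ by $g^2$ or $g^{-2}$ at most exchanges the strong foliations. So in this subsection we may assume that the eigenvalues of $A$ are $0<\lambda_s<1<\lambda_c<\lambda_u$.

We work in $\RR^3$. Let $h$ be the lift of the Franks semiconjugacy from $g$ to $A$, and write $h=(h^s,h^c,h^u)$ in an eigenbasis of $A$. The map $h$ is at bounded distance from the identity and commutes with integer translations. By \cite{Po,Ur} (see \cite[Section 2.1]{HUY}), $g$ is dynamically coherent and has global product structure. Moreover, $h$ sends stable, center, center-stable and center-unstable leaves to the corresponding leaves of $A$, and the fibers of $h$ are points or compact center arcs. It follows that:
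\begin{itemize}
\item the center leaves are the level sets of $(h^s,h^u)$, and $h^c$ maps each of them monotonically onto $\RR$, which orients them;
\item each stable leaf is parametrized by $h^s\in\RR$, and $h^c$ and $h^u$ are constant on it;
\item each unstable leaf is parametrized by $h^u\in\RR$, and $h^s$ is constant on it.
\end{itemize}
The eigenlines of $A$ are dense in $\TT^3$. In particular, the pairs of coordinates $(n^u,n^c)$ of the vectors $n\in\ZZ^3$ are dense in $\RR^2$. The use of these dense translations is familiar from the study of joint integrability; see for instance \cite{GS}.

\begin{lemma}\label{l.transverse}
If $g$ is accessible, then $\cF^u$ is $s$-transverse and $\cF^s$ is $u$-transverse.
\end{lemma}

\begin{proof}
Let $\ell\subset\RR^3$ be a leaf of one strong foliation. Let $\Sigma$ be the union of the leaves of the other strong foliation through the points of $\ell$. The surface $\Sigma$ meets every center leaf exactly once. So $h(\Sigma)$ is the graph $h^c=H(h^s,h^u)$ of a continuous function $H$.

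\smallskip
\noindent{\bf Claim.} \emph{For some $n\in\ZZ^3$, the translate $\Sigma+n$ has points strictly above $\Sigma$ and points strictly below $\Sigma$, along center leaves.}
\smallskip

Suppose not. We first show that $H(a,b)$ does not depend on $a$. If $\ell$ is an unstable leaf, this holds because $h^c$ is constant on stable leaves. If $\ell$ is a stable leaf, then $h(\ell)$ is a line $\{h^u=b_0,\ h^c=c_0\}$. Suppose that $H(\cdot,b)$ is not constant for some $b$. Then we can choose $n$ so that $H(\cdot,b_0+n^u)$ takes values on both sides of $c_0+n^c$. So $\ell+n\subset\Sigma+n$ has points on both sides of $\Sigma$, a contradiction.

Thus $H(a,b)=\gamma(b)$ in both cases. For no $n\in\ZZ^3$ does the function $\gamma(b-n^u)+n^c-\gamma(b)$ take both signs. By the density of $(n^u,n^c)$, the difference $\gamma(b-b')-\gamma(b)$ is independent of $b$ for every $b'$. Hence $\gamma$ is affine.

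So the image under $h$ of an unstable leaf in $\Sigma$ is a line. Under $g^{-k}$ its slope is multiplied by $(\lambda_u/\lambda_c)^k$. By compactness of $\TT^3$, the variation of $h^c$ is uniformly bounded on unstable arcs along which $h^u$ varies by at most one. Therefore the slope is zero.

Let $Y$ be the union of the unstable leaves on which $h^c$ is constant. This set is non-empty, closed and $\ZZ^3$-invariant, so $h(Y)=\RR^3$. Given $x\in\RR^3$ and $\eta>0$, the center leaf of $x$ contains points of $Y$ with $h^c=h^c(x)\pm\eta$. The leaf $\cF^u(x)$ stays between their unstable leaves, inside the center-unstable leaf of $x$. As $\eta$ is arbitrary, $x\in Y$. So $h^c$ is constant on all strong leaves, and it takes only countably many values on the preimage in $\RR^3$ of an accessibility class. This contradicts accessibility and proves the claim.

\smallskip
We now deduce that $\cF^u$ is $s$-transverse; the other case is symmetric. Let $\ell=\cF^u(x)$, and let $n$ be given by the claim. For $b\in\RR$, let $y(b)\in\ell$ and $y'(b)\in\ell+n$ be the points with $h^u=b$. Join $y(b)$ to $y'(b)$ by a stable arc followed by a center arc. The surfaces $\Sigma$ and $\Sigma+n$ are unions of stable leaves, so their relative position on a center leaf depends only on $h^u$. By the claim, the signed length of the center arc takes both signs as $b$ ranges over some compact interval.

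This configuration persists when $x$ is moved slightly. By compactness of $\TT^3$, it exists for every $x$, with stable arcs of length at most some uniform $R$. Given $\eta$, choose $k$ such that $g^k$ maps stable arcs of length $R$ to arcs of length less than $\eta$. Take the configuration at $g^{-k}x$ and apply $g^k$. The signed length of the center arc is still a continuous function taking both signs. So there is a subinterval on which its absolute value is less than $\eta$, and at whose endpoints it has opposite signs. Projecting to $\TT^3$ gives the required paths in the leaf of $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{m.DA}}
Let $f$ be a volume preserving $C^2$ DA diffeomorphism. If $f$ is not accessible, then it is Anosov \cite{GS,HS}. It is then robustly mixing, by structural stability. So assume that $f$ is accessible.

The center of $f$ is not neutral. Indeed, take a center arc in $\RR^3$ whose image under $h$ is not a point. Its iterates have unbounded diameter, since the iterates of its image under $A$ do. By Theorem~\ref{m.mixing}, $f$ is robustly mixing.

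Replacing $f$ by $f^{-1}$ if necessary, assume that $\lambda^c(m)\ge0$. Accessibility is $C^1$ open \cite{Di}. So by Corollary~\ref{c.tame} and Lemma~\ref{l.SH}, $f$ has a neighborhood $\cU$ consisting of accessible, mixing DA diffeomorphisms with the SH property. By Lemma~\ref{l.transverse} and Theorem~\ref{t.ACW}, the foliation $\cF^u_g$ is minimal for every $C^2$ diffeomorphism $g\in\cU$.

Next we show that $\cF^s_f$ is minimal. Let $\Lambda$ be a non-empty compact invariant set saturated by stable leaves. If $\Lambda$ contains a disk which is tame for $f^{-1}$, then $\Lambda=\TT^3$ by Corollary~\ref{c.tame}. Otherwise $f^{-1}$ has the SH property on $\Lambda$, by Lemma~\ref{l.SH}, and $\Lambda=\TT^3$ by Theorem~\ref{t.ACW}(a). So $\cF^s_f$ is minimal by Theorem~\ref{t.ACW}(b).

Since $f$ has the SH property and $\cF^s_f$ is minimal, the theorem of Pujals and Sambarino \cite{PS} shows that $\cF^s_g$ is minimal for every $g$ in a $C^1$ neighborhood of $f$. After shrinking $\cU$, this proves (1), and also (2) when $\lambda^c(m)>0$. If $\lambda^c(m)=0$, the same argument applies to $f^{-1}$ and gives the robust minimality of $\cF^u$ as well. \qed

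\end{document}
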